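\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\cE}{\mathcal E}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Quasiregular ellipticity of open $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65; Secondary 57K30}
\keywords{quasiregular ellipticity, Whitehead manifold, Hardy inequality, bounded cohomology}

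\begin{abstract}
We classify the open orientable $3$-manifolds with finitely generated fundamental group which, in some Riemannian metric, receive a non-constant quasiregular map from $\R^3$. In particular, neither the Whitehead manifold nor the Whitehead decomposition space is quasiregularly elliptic.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the topology of open $3$-manifolds that receive quasiregular maps from $\R^3$. All $3$-manifolds are connected and oriented. A continuous map $f\colon\R^3\to M$ into a Riemannian $3$-manifold is \emph{quasiregular} if it belongs to $W^{1,3}_\loc$ and $\|Df\|^3\le KJ_f$ almost everywhere for some $K\ge1$. We call $M$ \emph{quasiregularly elliptic} if a non-constant quasiregular map exists for some Riemannian metric on $M$. The metric need not be complete.

The basic test case is the Whitehead continuum $\Wh\subset\bS^3$, the intersection of a nested sequence of solid tori, each placed in the preceding one in the pattern of the Whitehead link. Its complement $W$ is contractible but not homeomorphic to $\R^3$. The quotient $\bS^3/\Wh$ carries the self-similar metrics of Semmes \cite{Se}, which are Riemannian, up to a bilipschitz change, away from the point $[\Wh]$. Pankka, Rajala, and Wu \cite{PRW} asked whether there is a non-constant quasiregular map
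\begin{enumerate}
\item from $\R^3$ to $W$ with some Riemannian metric, or
\item from $\R^3$ to $\bS^3/\Wh$ with a Semmes metric.
\end{enumerate}
They excluded maps of bounded length distortion in both cases, and proper quasiregular maps in the first. We show that both questions have a negative answer.

\begin{theorem}\label{thm:W}
The Whitehead manifold is not quasiregularly elliptic. More generally, $\R^3$ is the only contractible quasiregularly elliptic $3$-manifold.
\end{theorem}

\begin{theorem}\label{thm:Wh}
For every Semmes metric $d$, every quasiregular map $\R^3\to(\bS^3/\Wh,d)$ is constant.
\end{theorem}

Theorem \ref{thm:W} is a special case of the following classification, which is our main result.

\begin{theorem}\label{thm:main}
An open $3$-manifold with finitely generated fundamental group is quasiregularly elliptic if and only if it is diffeomorphic to
\begin{enumerate}
\item[(i)] a spherical space form with a non-empty finite set removed, or
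\item[(ii)] $\bS^1\times\R^2$, $\bT^2\times\R$, or the orientable line bundle over the Klein bottle.
\end{enumerate}
\end{theorem}

Without finite generation, only one further family of manifolds can occur. We say that $M$ is a \emph{cabled union} if it is an increasing union of solid tori $V_k$ in which $V_k$ is a tubular neighborhood of a cable, of winding number at least two, of the core of $V_{k+1}$. The complement of the standard dyadic solenoid in $\bS^3$ is an example.

\begin{theorem}\label{thm:infinite}
A quasiregularly elliptic $3$-manifold whose fundamental group is not finitely generated is a cabled union.
\end{theorem}

We expect that no cabled union is quasiregularly elliptic, so that Theorem \ref{thm:main} holds with no hypothesis on the fundamental group. We have not proved this; see Remark \ref{rmk:cable}.

For closed $3$-manifolds the classification follows from the work of Jormakka \cite{Jo} and geometrization: the quasiregularly elliptic ones are the quotients of $\bS^3$, $\bS^2\times\bS^1$, and $\bT^3$. The more recent obstructions in \cite{Pr,HP,MP} also concern closed targets. For open targets with arbitrary metrics, Holopainen and Rickman \cite{HR} bounded the number of ends, and Pankka and Rajala \cite{PR} bounded the growth of the fundamental group and classified the quasiregularly elliptic link complements. Neither obstruction distinguishes $W$ from $\R^3$.

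The difficulty is that the metric may degenerate arbitrarily along an end. We transport a Whitney partition of unity from $\R^3$ to the universal cover of the end, and show that its gradient satisfies a Hardy inequality with a constant independent of how far out we go. This rules out infinitely many hyperbolic pieces in the end. An argument of Picard type then rules out infinitely many knotted Seifert pieces.

Several ingredients are borrowed. Representing bounded cocycles by forms built from a partition of unity is Gromov's smoothing technique \cite{Gr}, and the summation over a tree in Section \ref{sec:hyperbolic} follows \cite{BBF}. The passage from Gromov norms to tori and graph manifolds parallels the proof by Bargagnati and Frigerio \cite{BF} that contractible $3$-manifolds other than $\R^3$ have infinite simplicial volume. The equidistribution of counting functions goes back to Mattila and Rickman \cite{MR}. Section \ref{sec:knots} adapts the crowding argument behind Rickman's Picard theorem, as presented in \cite{BP}.

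In Section \ref{sec:ends} we state a structure theorem for ends (Theorem \ref{thm:ends}) and deduce the four theorems above from it. The Hardy inequality is established in Section \ref{sec:Hardy}. The first two parts of Theorem \ref{thm:ends} are proved in Section \ref{sec:hyperbolic} and the third in Section \ref{sec:knots}.

\section{Ends of quasiregularly elliptic $3$-manifolds}\label{sec:ends}

We use standard $3$-manifold theory, including geometrization, for which we refer to \cite{He,AFW}. Maps from $\R^3$ lift, so every cover of a quasiregularly elliptic manifold is quasiregularly elliptic. We need two known facts on a quasiregularly elliptic manifold $M$.
\begin{itemize}
\item[(E)] $M$ has finitely many ends \cite{HR}.
\item[(G)] Finitely generated subgroups of $\pi_1(M)$ have polynomial growth \cite[Theorem 1.3]{PR}. In particular, $\pi_1(M)$ has no free subgroup of rank two.
\end{itemize}
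If $M$ is open, then every embedded torus in $M$ separates. Otherwise the dual infinite cyclic cover would have infinitely many ends, contrary to (E).

\subsection{Statement}

A pair $(C,Y)$ is \emph{admissible} if $C\subset M$ is a compact connected smooth $3$-submanifold and $Y$ is a component of $M\setminus C$ with non-compact closure and $\pi_2(Y)=0$. A \emph{piece} is a compact connected $3$-submanifold of $Y$ bounded by tori that are incompressible in $Y$.

\begin{theorem}\label{thm:ends}
Let $M$ be an open quasiregularly elliptic $3$-manifold and $(C,Y)$ an admissible pair. Let $\mathcal Q$ be a family of pairwise disjoint pieces which is locally finite in $M$.
\begin{enumerate}
\item[(a)] The class in $H_2(Y;\Z)$ of $\partial Y$, pushed into $Y$, is represented by disjoint embedded tori.
\item[(b)] Only finitely many $Q\in\mathcal Q$ have interiors admitting complete hyperbolic metrics of finite volume.
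\item[(c)] Suppose $C$ contains a loop of infinite order in $\pi_1(M)$. Then only finitely many $Q\in\mathcal Q$ are torus knot exteriors for which $\pi_1(Q)\to\pi_1(M)$ is trivial.
\end{enumerate}
\end{theorem}

In the rest of this section we assume Theorem \ref{thm:ends}.

\subsection{Irreducible manifolds}

\begin{proposition}\label{prop:irreducible}
Let $M$ be an open quasiregularly elliptic $3$-manifold.
\begin{enumerate}
\item[(I)] If $M$ is irreducible and $\pi_1(M)$ has an element of infinite order, then $M$ is a cabled union or one of the manifolds in Theorem \ref{thm:main}(ii).
\item[(II)] If $M$ is simply connected, then every contractible connected summand of $M$ is homeomorphic to $\R^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (I) let $N=M$. In case (II) suppose that $N$ is a contractible summand other than $\R^3$; it is one-ended, and irreducible by the Poincar\'e conjecture. In both cases there is a compact connected submanifold $C_N\subset N$ which lies in no ball. In case (I) we take $C_N$ to contain a loop of infinite order. In case (II) we use the fact that an increasing union of open $3$-balls is $\R^3$, and we let the interior of $C_N$ contain the balls at which the connected sum is formed. Enlarging $C_N$, we may assume that each component of $N\setminus C_N$ is a neighborhood of exactly one end.

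Let $Y$ be one of these components. A sphere in $Y$ bounds a ball in $N$. This ball cannot contain $C_N$, so it lies in $Y$. Thus $Y$ is irreducible and $\pi_2(Y)=0$. Let $C$ be $C_N$ with the open connected sum balls, if any, removed. Then $(C,Y)$ is admissible in $M$, and the same holds for all larger choices of $C_N$.

\emph{Step 1: tori.} A proper ray in $Y$ from $C$ to the end has intersection number $\pm1$ with the class in Theorem \ref{thm:ends}(a). Since tori separate, one of the tori given by (a) separates $C$ from the end. Applying this to larger and larger $C_N$, we obtain disjoint tori $T_1,T_2,\ldots$ in $Y$ which tend to the end and separate it from $C$. They are incompressible in $Y$, since a compression would produce a sphere that is not null-homologous in $Y$.

Let $E_k$ be the closed side of $T_k$ containing the end, and $M_k=E_k\setminus\interior E_{k+1}$. Then $M_k$ is compact and irreducible, and its JSJ tori are incompressible in $Y$. We apply Theorem \ref{thm:ends}(b) to the JSJ pieces, shrunk so as to be disjoint. After discarding finitely many $T_k$, all of them are Seifert fibered. We add to the sequence $(T_k)$ those JSJ tori that separate $C$ from the end. Now each $M_k$ contains a Seifert piece $P_k$ with $T_k\cup T_{k+1}\subset\partial P_k$. Every other boundary torus of $P_k$ bounds a union of Seifert pieces in $M_k$, which we call a \emph{branch}.

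\emph{Step 2: some $T_k$ is incompressible in $N$.} This can only happen in case (I). For $j\ge k$ the group $\pi_1(P_j)$ injects into $\pi_1(M)$. The base orbifold of $P_j$ has at least two boundary components, so by (G) it is an annulus without cone points. Hence $M_j=P_j$ is a product and $E_k\cong\bT^2\times[0,\infty)$.

\emph{Step 3: every $T_k$ is compressible in $N$.} Compressing a separating torus in $N$ gives a sphere, which bounds a ball. Therefore either the side of the torus containing the compressing disk is a solid torus, or the opposite side lies in a ball. For $T_k$ the disk lies outside $E_k$, and $E_k$ is non-compact. Hence $T_k$ bounds a solid torus $V_k$, and $N=\bigcup_kV_k$.

The boundary of a branch now lies in a solid torus, so it compresses. It does so on the outside of the branch, which is non-compact. Hence every branch lies in a ball. An innermost Seifert piece of a branch has a single, incompressible, boundary torus and embeds in $\bS^3$. It is therefore the exterior of a non-trivial torus knot, and its fundamental group maps trivially to $\pi_1(N)$.

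Suppose that the meridian of $V_k$ is not a fiber of $P_k$. Then the fibration extends to $P_k\cup V_k$. If there were a branch, this Seifert manifold would have at least two boundary components, hence incompressible boundary. So would $V_{k+1}$, which is absurd. Thus $V_{k+1}$ is Seifert fibered, with the core of $V_k$ as a fiber. Either $M_k$ is a product, or the core of $V_k$ is a cable of winding number at least two.

Suppose that the meridian of $V_k$ is a fiber of $P_k$. A vertical annulus from $T_k$ to $T_{k+1}$ and a meridian disk of $V_k$ form a properly embedded disk in $V_{k+1}$ which crosses the core of $V_k$ once. Thus the winding number is $\pm1$. If $M_k$ has no branch, then $\pi_1(V_{k+1})=\Z$ is the orbifold group of the base of $P_k$, so $M_k$ is a product.

All winding numbers are non-zero, so $\pi_1(N)\ne1$. Together with Step 2, this proves (II). In case (I), Theorem \ref{thm:ends}(c) shows that only finitely many $M_k$ have a branch. Hence $M$ is $\bS^1\times\R^2$ or a cabled union.

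It remains to finish case (I) when Step 2 applies to every end. Then $M$ is the interior of a compact irreducible manifold with non-empty incompressible toral boundary. By (G), this manifold has no hyperbolic JSJ piece and no Seifert piece with hyperbolic base. It is therefore $\bT^2\times[0,1]$ or the twisted $I$-bundle over the Klein bottle.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:W}, \ref{thm:main}, and \ref{thm:infinite}]
Let $M$ be open and quasiregularly elliptic, with universal cover $\widetilde M$. A simply connected $3$-manifold with at least two ends has $\pi_2=H_2\ne0$, so it contains an embedded sphere with two non-compact sides. By (E) and induction, $\widetilde M$ is a finite connected sum of one-ended simply connected manifolds, and these are contractible. By Proposition \ref{prop:irreducible}(II), $\widetilde M\cong\bS^3\setminus F$ for a finite non-empty set $F$. This proves Theorem \ref{thm:W}.

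Suppose $\pi_1(M)$ is finite. Its action extends to $\bS^3$. By Smith theory, an orientation preserving homeomorphism of $\bS^3$ of prime order fixes a circle or nothing, so the extended action is free. By geometrization, $M$ is as in Theorem \ref{thm:main}(i).

Suppose $\pi_1(M)$ is infinite. If $F$ had two or more points, we could choose a sphere $\Sigma\subset\widetilde M$ separating $F$ and a deck transformation $g$ which fixes every end and moves $\Sigma$ off itself. The region between $\Sigma$ and $g\Sigma$ would be compact, and its translates under the powers of $g$ would cover $\widetilde M$. Then $M$ would be compact. Thus $\widetilde M\cong\R^3$, so $M$ is irreducible and $\pi_1(M)$ is torsion free. Proposition \ref{prop:irreducible}(I) now gives Theorem \ref{thm:infinite}. It also gives the necessity in Theorem \ref{thm:main}, because the fundamental group of a cabled union is a strictly increasing union of cyclic groups.

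Conversely, the manifolds in (ii) are flat quotients of $\R^3$. By Rickman's theorem \cite{Ri85}, any given finite subset of $\bS^3$ is omitted by some non-constant quasiregular map $\R^3\to\bS^3$. Composing with the covering map onto a space form gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Wh}]
Quasiregular maps into $\bS^3/\Wh$ are defined as in \cite{OR,PRW}: a non-constant one is sense-preserving, discrete, and open, and its linear distortion is finite everywhere and essentially bounded. Such a map $f$ omits $[\Wh]$. This is shown in \cite{PRW} by modulus estimates, and it also has the following topological proof.

Let $Y\subset W$ be a neighborhood of the end with $\pi_2(Y)=0$, as in the proof of Proposition \ref{prop:irreducible}. Suppose $f(x)=[\Wh]$. Choose a closed ball $B$ centered at $x$ with $f(B\setminus\{x\})\subset Y$, and cap off $f|\partial B$ in $Y$. This gives a proper map $\bS^3\setminus\{x\}\to W$. Its degree is zero, since it omits $W\setminus Y$, but is positive at points of $f(B)$ near $[\Wh]$. This is a contradiction.

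Thus $f$ is a quasiregular map into $W$ with a Riemannian metric, contrary to Theorem \ref{thm:W}.
\end{proof}

\section{A Hardy inequality in the target}\label{sec:Hardy}

From now on, $f\colon\R^3\to M$ is a non-constant quasiregular map into an open Riemannian $3$-manifold and $(C,Y)$ is admissible. Let $\pi\colon X\to Y$ be the universal cover and $\Gamma$ its deck group. Note that $X$ is contractible. The letter $c$ denotes constants which depend only on these data.

\subsection{Preliminaries}

A \emph{test function} is a bounded continuous function $w\in W^{1,3}_\loc(M)$ whose energy $\cE(w)=\int_M|\nabla w|^3$ is finite.

We recall some facts from \cite[Chapters I and II]{Ri} and \cite[Chapter 14]{HKM}. They are local in the target and apply also to lifts of $f$. The map $f$ is sense-preserving, discrete, and open, and paths have maximal lifts. Write $\lambda=\|(Df)^{-1}\|$ and $\Sigma[g](y)=\sum_{x\in f^{-1}(y)}g(x)$. For Borel functions $g\ge0$ and test functions $w$, change of variables gives
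\begin{equation}\label{eq:change}
\int_M\Sigma[g\lambda^3]\le c\int_{\R^3}g,\qquad
\int_{\R^3}g\,|\nabla(w\circ f)|^3\le c\int_M\Sigma[g]\,|\nabla w|^3.
\end{equation}
For $\varphi\in C_c^\infty(\R^3)$, the push-forward $f_*\varphi(y)=\sum_{x\in f^{-1}(y)}i(x,f)\varphi(x)$, where $i(x,f)$ is the local index, is a compactly supported test function. Almost everywhere, $f_*\varphi=\Sigma[\varphi]$ and $|\nabla f_*\varphi|\le\Sigma[|\nabla\varphi|\lambda]$. For $\varphi\ge0$, H\"older's inequality and \eqref{eq:change} then give
\begin{equation}\label{eq:push}
\cE\big((f_*\varphi^3)^{1/3}\big)\le c\int_{\R^3}|\nabla\varphi|^3.
\end{equation}

Fix compact collar neighborhoods $C'$ of $C$ and $C''$ of $C'$. Fix smooth functions $\eta,\eta'\colon M\to[0,1]$ with $\eta=0$ on $C$, $\eta=1$ off $C'$, $\eta'=0$ on $C'$, and $\eta'=1$ off $C''$. Let $D\subset C$ be a small ball and $w_D$ the mean of $w$ over $D$. By the Poincar\'e inequality,
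\begin{equation}\label{eq:poincare}
\int_{C''}|w-w_D|^3\le c\,\cE(w),\qquad \cE\big(\eta(w-w_D)\big)\le c\,\cE(w).
\end{equation}

Choose $\varphi_j\in C_c^\infty(\R^3)$ with $0\le\varphi_j\le1$, $\varphi_j=1$ on $B(0,1)$, and $\int|\nabla\varphi_j|^3\to0$. Put $\nu_j=f_*\varphi_j^3$, and let $A_j^{1/3}\ge1$ be the mean of $\nu_j^{1/3}$ over a fixed ball in $f(B(0,1))$. By \eqref{eq:push} and the Poincar\'e inequality, the functions $(\nu_j/A_j)^{1/3}$ have energies tending to $0$ and converge to $1$ in $L^3_\loc$. In particular, $f(\R^3)$ has full measure. Fix a Lipschitz function $\theta\colon\R\to[0,1]$ supported in $[1/2,2]$ with $\theta(1)=1$. The functions $\theta_j=\theta((\nu_j/A_j)^{1/3})$ have compact support, and
\begin{equation}\label{eq:theta}
\cE(\theta_j)\to0,\qquad \theta_j\to1\ \text{ in }L^3_\loc(M).
\end{equation}
Multiplying $1-\theta_j$ by a fixed cutoff and smoothing, we see that $M$ is \emph{parabolic}: there are smooth functions of arbitrarily small energy which vanish on a given compact set and equal $1$ off a larger compact set.

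Let $L\subset M\setminus C$ be a smooth $3$-submanifold which is closed in $M$ and has compact boundary. Let $\capa L$ be the least energy of a test function which is $0$ on $C$ and $1$ on $L$. The minimizer $u_L$ has values in $[0,1]$, and is $3$-harmonic and locally Lipschitz off $C\cup L$. Testing its Euler--Lagrange equation with $|w|^3(1-u_L)$ and applying H\"older's inequality, we get
\begin{equation}\label{eq:cacc}
\int_M|w|^3|\nabla u_L|^3\le27\,\cE(w)
\end{equation}
for every test function $w$ vanishing on $C$.

\subsection{The inequality}

Let $S=f^{-1}(C)$, which is non-empty, and $d(x)=\dist(x,S)$.

\begin{lemma}\label{lem:Hardy}
Every continuous compactly supported $v\in W^{1,3}(\R^3)$ which vanishes on $S$ satisfies
\[
\int_{\R^3\setminus S}|v|^3d^{-3}\le c\int_{\R^3}|\nabla v|^3.
\]
\end{lemma}

\begin{proof}
This Hardy inequality holds whenever $S$ is unbounded and uniformly perfect \cite{Le,KS}. It therefore suffices to show that $\partial B$ meets $S$ for every ball $B$ centered at a point $x\in S$.

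If not, $f(\partial B)$ lies in a component $Y'$ of $M\setminus C$. The degree of $f|B$ is locally constant off $f(\partial B)$, positive at $f(x)$, and zero off $f(\overline B)$. If $Y'\ne Y$, the degree is positive on the connected set $C\cup Y$. This is impossible, since $C\cup Y$ is not relatively compact. If $Y'=Y$, we may cap off $f|\partial B$ in $Y$, since $\pi_2(Y)=0$. We obtain a map $\bS^3\to M$ of positive degree, which is impossible since $M$ is open.
\end{proof}

For a Sobolev function $p$ on $X$, the $\Gamma$-invariant function $\sum_{\gamma\in\Gamma}|\nabla(p\circ\gamma)|$ is called the \emph{density} of $p$. We identify $\Gamma$-invariant functions on $X$ with functions on $Y$.

\begin{proposition}\label{prop:Hardy}
Let $Z\subset Y\setminus C''$ be compact. There is a compactly supported Lipschitz function $\chi\colon Y\to[0,1]$, equal to $1$ on $Z$ and to $0$ on $Y\cap C'$, with the following property. For every $\varepsilon\in(0,1]$ there is a compactly supported Lipschitz function $p\ge0$ on $X$ such that $\sum_\gamma p\circ\gamma=\chi$ and the density $\rho$ of $p$ satisfies
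\begin{equation}\label{eq:Hardy}
\int_Y|w|^3\rho^3\le c\,\cE(w)+\varepsilon\sup|w|^3
\end{equation}
for all test functions $w$ vanishing on $C$. The constant $c$ does not depend on $Z$ or $\varepsilon$.
\end{proposition}

Since $\rho=0$ almost everywhere on $Y\cap C'$, the choice $w=\eta$ gives
\begin{equation}\label{eq:volume}
\int_Y\rho^3\le c.
\end{equation}

\begin{proof}
Let $L$ be the complement of a large relatively compact smooth domain. As this domain exhausts $M$, parabolicity gives $\capa L\to0$. By the Poincar\'e and Harnack inequalities, $u_L\to0$ locally uniformly in $M\setminus C$. Fix $L$ so that $u_L\le1/2$ on $Z$, and define $\chi=\eta'\min\{1,(3-4u_L)_+\}$ on $Y$. By \eqref{eq:poincare} and \eqref{eq:cacc},
\begin{equation}\label{eq:chi}
\int_Y|w|^3|\nabla\chi|^3\le c\,\cE(w)
\end{equation}
whenever $w$ vanishes on $C$. Let $Z'\subset Y$ be a compact neighborhood of $\supp\chi$.

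The open set $f^{-1}(Y)$ is a union of components of $\R^3\setminus S$. Let $(\psi_i)$ be a smooth Whitney partition of unity on it, with $\psi_i$ supported in a ball $B_i\subset f^{-1}(Y)$ and $\sum_i|\nabla\psi_i|\le c/d$. Choose lifts $f_i\colon B_i\to X$ of $f|B_i$, and set
\[
g_j=\sum_i(f_i)_*(\varphi_j^3\psi_i),\qquad
h_j=\Sigma\big[(|\nabla\varphi_j|^3+\varphi_j^3d^{-3})\lambda^3\big].
\]
Only finitely many terms of $g_j$ are non-zero over $Z'$, and $\sum_\gamma g_j\circ\gamma=\nu_j$. The density of $g_j$ is at most
\[
\Sigma\big[(3\varphi_j^2|\nabla\varphi_j|+c\,\varphi_j^3/d)\lambda\big]\le c\,\nu_j^{2/3}h_j^{1/3}.
\]

Fix a smooth function $p_0\ge0$ on $X$ whose translates form a locally finite partition of unity, and let $\rho_0$ be its density. The translates of
\[
p_j=\theta_j\,g_j/\nu_j+(1-\theta_j)p_0,\qquad j\ge1,
\]
also sum to $1$. Since $A_j/8\le\nu_j\le8A_j$ on $\supp\theta_j$, the density $\rho_j$ of $p_j$ satisfies
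\[
\rho_j\le c\,\theta_j(h_j/A_j)^{1/3}+2|\nabla\theta_j|+(1-\theta_j)\rho_0.
\]
By \eqref{eq:theta}, the last two terms tend to $0$ in $L^3(Z')$.

Let $w$ be a test function with $|w|\le1$ and $w=0$ on $C$. The function $v=\varphi_j\cdot((w\theta_j)\circ f)$ vanishes on $S$. By \eqref{eq:change} and Lemma \ref{lem:Hardy},
\begin{align*}
\int_Y|w|^3\theta_j^3h_j
&\le c\int_{\R^3}|\nabla\varphi_j|^3+c\int_{\R^3\setminus S}|v|^3d^{-3}\\
&\le c\int_{\R^3}|\nabla\varphi_j|^3+c\int_M\nu_j|\nabla(w\theta_j)|^3\\
&\le c\int_{\R^3}|\nabla\varphi_j|^3+cA_j\big(\cE(w)+\cE(\theta_j)\big).
\end{align*}
Since $A_j\ge1$, we conclude that
\[
\int_{Z'}|w|^3\rho_j^3\le c\,\cE(w)+\delta_j,
\]
where $\delta_j\to0$ and $\delta_j$ does not depend on $w$.

Fix a large $j$. Mollify $p_j$ over $\interior Z'$ and divide by the sum of the translates. This gives a smooth function $p^\circ$ whose translates sum to $1$ and whose density is as close to $\rho_j$ in $L^3(\supp\chi)$ as we please. In view of \eqref{eq:chi}, the function $p=\chi p^\circ$ satisfies \eqref{eq:Hardy}.
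\end{proof}

\section{Tori and hyperbolic pieces}\label{sec:hyperbolic}

\subsection{Cocycles and forms}

Let $G$ be a subgroup of $\Gamma$ and $\Lambda$ a $G$-set. A \emph{$\Lambda$-partition} on a $G$-invariant open subset of $X$ is a locally finite partition of unity $s=(s_\xi)_{\xi\in\Lambda}$ by locally Lipschitz functions, with $s_{g\xi}\circ g=s_\xi$ for $g\in G$. Given a $G$-invariant alternating cocycle $b\colon\Lambda^{k+1}\to\R$, put
\[
\Omega_b(s)=\sum_{\xi_0,\dots,\xi_k}b(\xi_0,\dots,\xi_k)\,s_{\xi_0}\,ds_{\xi_1}\wedge\dots\wedge ds_{\xi_k}.
\]
This form descends to the quotient by $G$, and $|\Omega_b(s)|\le\sup|b|\,(\sum_\xi|\nabla s_\xi|)^k$. It is closed, by the cocycle identity and $\sum_\xi ds_\xi=0$. Applying this to $(1-t)s+ts'$ on the product with $[0,1]$, we see that $\Omega_b(s)-\Omega_b(s')$ has a $G$-invariant primitive supported in the closure of $\{s\ne s'\}$.

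If the vertices of a $G$-invariant triangulation are labelled equivariantly by $\Lambda$, then the barycentric coordinates define a $\Lambda$-partition. For this partition, the integral of $\Omega_b$ over a $k$-simplex is the value of $b$ on the labels of its vertices.

\begin{proof}[Proof of Theorem \ref{thm:ends}(a)]
Let $z$ be the class in question. We claim that its Gromov norm vanishes. Otherwise, by duality \cite{Gr} and the asphericity of $Y$, there is a bounded invariant alternating cocycle $b\colon\Gamma^3\to\R$ with $\langle b,z\rangle=1$.

Let $w$ be a smooth function which vanishes near $C''$ and equals $1$ off a compact set. Apply Proposition \ref{prop:Hardy} to a compact neighborhood $Z$ of $Y\cap\supp dw$. Over $\interior Z$, the functions $s_\gamma=p\circ\gamma^{-1}$ form a $\Gamma$-partition, and $\Omega_b(s)$ represents the class of $b$. The form $dw|Y$ is Poincar\'e dual to $\pm z$. Hence, by \eqref{eq:volume},
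\[
1=\Big|\int_Y\Omega_b(s)\wedge dw\Big|\le\sup|b|\int_Y\rho^2|\nabla w|\le c\sup|b|\,\cE(w)^{1/3}.
\]
This contradicts parabolicity, and the claim follows.

In some compact submanifold of $Y$, the class $z$ therefore has a representative of Gromov norm less than $2$. By Gabai's theorem \cite[Corollary 6.18]{Ga}, the Thurston norm in a compact oriented $3$-manifold is half the Gromov norm. Being an integer, it vanishes on this representative. So $z$ is represented by disjoint embedded spheres and tori. The spheres may be discarded, since $\pi_2(Y)=0$.
\end{proof}

\subsection{Partitions associated to pieces}\label{sec:tree}

Let $Q_1,\dots,Q_I$ be pairwise disjoint pieces in $Y\setminus C''$. Apply Proposition \ref{prop:Hardy} to a compact neighborhood $Z$ of their union. The planes in $X$ lying over the tori of $\partial Q_1,\dots,\partial Q_I$ are the edges of a tree on which $\Gamma$ acts. Its \emph{inner} vertices are the components of the sets $\pi^{-1}(Q_i)$. Its \emph{outer} vertices are the components of the rest of $X$.

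Fix an outer vertex $o$. For each outer vertex $e$, put
\[
s_e=\sum_{\gamma o=e}p\circ\gamma^{-1}+(1-\chi)\mathbf 1_e.
\]
Since $\chi=1$ near the pieces and $|\nabla\chi|\le\rho$, these functions form a $\Gamma$-equivariant locally Lipschitz partition of unity with $\sum_e|\nabla s_e|\le2\rho$.

Let $v$ be an inner vertex over $Q_i$, let $G_v\cong\pi_1(Q_i)$ be its stabilizer, and let $\Lambda_v$ be the set of its boundary planes. For $\xi\in\Lambda_v$, let $s^v_\xi$ be the sum of the functions $s_e$ over all $e$ lying beyond $\xi$, as seen from $v$. Then $s^v$ is a $\Lambda_v$-partition on $X$.

We compare $s^v$ with a second partition $\bar s^v$. Triangulate $Q_i$ and label the vertices of the lifted triangulation of $v$ equivariantly by $\Lambda_v$, giving each boundary vertex the plane that contains it. Let $\bar s^v$ be the barycentric partition on $v$, extended by $\bar s^v_\xi=1$ beyond $\xi$.

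\begin{lemma}\label{lem:compact}
The partitions $s^v$ and $\bar s^v$ agree outside a compact subset of $X/G_v$.
\end{lemma}

\begin{proof}
Choose a compact connected set $P\subset X$ which contains $\supp p$ and meets $o$. Suppose that $x$ lies beyond $\xi$ and $s^v_\xi(x)<1$. Then there is $\gamma$ with $x\in\gamma P$ for which $\gamma o$ is not beyond $\xi$. Hence $\gamma P$ meets $v$. Since $v/G_v$ is compact, such $\gamma$ lie in finitely many cosets $G_v\gamma$.
\end{proof}

Thus, for every cocycle $b$ of degree $k\ge1$ on $\Lambda_v$, the forms $\Omega_b(s^v)$ and $\Omega_b(\bar s^v)$ define the same class in $H^k_c(X/G_v)$.

\begin{proof}[Proof of Theorem \ref{thm:ends}(b)]
All but finitely many members of $\mathcal Q$ avoid $C''$. Let $Q_1,\dots,Q_I$ be hyperbolic ones among these. For $v$ over $Q_i$, identify $\Lambda_v$ with the set of parabolic fixed points of $G_v$ in $\partial\mathbb H^3$. Let $b_v$ be the signed volume of ideal tetrahedra, a cocycle bounded by an absolute constant. The ideal straightening of a triangulation has degree one \cite[Chapter 6]{Th}. Hence
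\[
\vol(Q_i)=\Big|\int_{X/G_v}\Omega_{b_v}(\bar s^v)\Big|=\Big|\int_{X/G_v}\Omega_{b_v}(s^v)\Big|,
\]
where $\vol$ is the hyperbolic volume.

Expand $\Omega_{b_v}(s^v)$ in the forms $s_{e_0}ds_{e_1}\wedge ds_{e_2}\wedge ds_{e_3}$. A coefficient vanishes unless $e_0,\dots,e_3$ lie beyond four different edges at $v$. For given $e_0,\dots,e_3$, at most one vertex of the tree has this property. Therefore $\sum_v|\Omega_{b_v}(s^v)|\le c\rho^3$, where the sum runs over all inner vertices. By \eqref{eq:volume},
\[
\sum_{i=1}^I\vol(Q_i)\le\int_Y\sum_v|\Omega_{b_v}(s^v)|\le c.
\]
Volumes of hyperbolic $3$-manifolds are bounded away from zero, so $I\le c$.
\end{proof}

\section{Knotted pieces}\label{sec:knots}

In this section we prove Theorem \ref{thm:ends}(c). Each torus knot exterior gives rise to a bump function on $M$, which lifts to disjointly supported bumps on $\widetilde M$. We find a ball in $\R^3$ whose image meets many of these bumps, although it has only enough energy for a bounded number of them.

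\subsection{A bump function}

We keep the notation of Section \ref{sec:tree}.

\begin{lemma}\label{lem:bump}
Suppose that $Q_1,\dots,Q_I$ are torus knot exteriors. Then there are a domain $R\subset\{\chi>0\}$, a smooth solid torus $L\subset R$, and a Lipschitz function $\psi\colon M\to[0,1]$ vanishing off $R$, such that
\begin{enumerate}
\item[(i)] the image of $\pi_1(R)$ in $\Gamma$ is conjugate into $\pi_1(Q_i)$ for some $i$;
\item[(ii)] the core of $L$ has infinite order in $\Gamma$;
\item[(iii)] $\psi=1$ on $L$, $|\nabla\psi|\le20\rho$, and $\cE(\psi)\le c/I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an inner vertex $v$, put $m_v=\max_\xi s^v_\xi$ and $U_v=\{m_v<1/2\}$. If $v\ne v'$, then every outer vertex lies beyond the edge at $v$ which leads to $v'$, or beyond the edge at $v'$ which leads to $v$. Hence $m_v+m_{v'}\ge1$, and the sets $U_v$ are pairwise disjoint. It follows that $U_v/G_v$ embeds in $Y$, and that vertices over different pieces give disjoint images. These images lie in $\{\chi>0\}$, since $m_v=1$ where $\chi=0$. By \eqref{eq:volume}, we may fix $v$, lying over some $Q_i$, so that the integral of $\rho^3$ over $U_v/G_v$ is at most $c/I$.

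The knot is non-trivial, since $\partial Q_i$ is incompressible. So $Q_i$ is Seifert fibered over a hyperbolic orbifold, $G_v$ acts on $\mathbb H^2$, and $\Lambda_v$ is the set of parabolic fixed points. Let $b$ be the signed area of ideal triangles. Let $F\subset Q_i$ be the fiber surface of the knot, which is a finite cover of the base orbifold. Let $\beta$ be a closed $1$-form on $X/G_v$ whose restriction to $Q_i$ is dual to $F$. Straightening a triangulation of $F$, we get
\begin{equation}\label{eq:area}
\Big|\int_{X/G_v}\Omega_b(\bar s^v)\wedge\beta\Big|=\Big|\int_F\Omega_b(\bar s^v)\Big|=\operatorname{area}(F)>0.
\end{equation}

On the set $\{m_v>1/3\}$, define a partition $t$ by normalizing the functions $(s^v_\xi-1/3)_+$. At each point at most two of the $t_\xi$ are non-zero, so $\Omega_b(t)=0$ almost everywhere. Let $\tau\colon[0,1]\to[0,1]$ be Lipschitz, equal to $1$ on $[0,0.35]$ and to $0$ on $[0.38,1]$, and put
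\[
s'=\tau(m_v)s^v+(1-\tau(m_v))t.
\]
By Lemma \ref{lem:compact}, $s'=\bar s^v$ outside a compact subset of $X/G_v$. Hence the first integral in \eqref{eq:area} is unchanged when $\bar s^v$ is replaced by $s'$. The closed form $\Omega_b(s')$ is supported in the compact set $\{m_v\le0.38\}/G_v$. Consequently $\beta$ is not exact on the open set $\{m_v<0.4\}/G_v$.

This open set therefore contains a smooth embedded loop with non-zero $\beta$-period, and the loop has infinite order in $G_v$. Let $L$ be a thin tubular neighborhood of the loop, and $R$ the component of $U_v/G_v\subset Y$ containing $L$. Define $\psi=\min\{1,5-10m_v\}$ on $R$ and $\psi=0$ elsewhere.
\end{proof}

\subsection{Balls that cover many sheets}

Let $\Pi$ be the deck group of the universal cover $\widetilde M$, and $\tilde f\colon\R^3\to\widetilde M$ a lift of $f$. We now assume that $C$ contains a loop representing an element $\sigma\in\Pi$ of infinite order.

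Let $\mu$ be the measure on $\R^3$ with density $J_f\mathbf 1_{f^{-1}(D)}$. It is locally finite, non-atomic, and carried by $S$. Its total mass is infinite, since $\tilde f(\R^3)$ has full measure in $\widetilde M$ and $\Pi$ is infinite. For each $a\ge1$ we fix a ball $B_a$ with
\begin{equation}\label{eq:hunt}
\mu(B_a)\ge a,\qquad\mu(16B_a)\le ca.
\end{equation}
Such balls exist by Rickman's hunting argument \cite{BP}. Indeed, $16B$ is covered by a fixed number $c$ of balls with half the radius of $B$. If no ball satisfied \eqref{eq:hunt}, we could pass repeatedly from a ball of mass at least $a$ to a nearby one of half the radius, and so find an atom.

\begin{lemma}\label{lem:sheets}
There is a constant $c_1$ with the following property. For every integer $q\ge1$ there is $a_q$ such that, whenever $a\ge a_q$ and $L\subset M\setminus C'$ is a smooth solid torus with $a\capa L>c_1$, the set $\tilde f(2B_a)$ contains more than $q$ points lying over a single point of $L$.
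\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $B_a$, supported in $2B_a$, and with $\int|\nabla\varphi|^3\le c$. By \eqref{eq:push}, the function $H=(\tilde f_*\varphi^3)^{1/3}$ has energy at most $c$ on $\widetilde M$.

For $y\in M$ with a lift $\tilde y$, let $\Phi(y)$ be the distance in $\ell^3(\Pi)$ from $(H(g\tilde y))_{g\in\Pi}$ to the set of vectors with at most $q$ non-zero entries. This does not depend on the lift. Since distance functions are $1$-Lipschitz, $\Phi$ is a test function with $\cE(\Phi)\le c$. Here and below, $c$ does not depend on $q$.

Fix a lift $\widetilde D$ of $D$, and let $t_g$ be the mean of $H$ over $g\widetilde D$. Apply the Poincar\'e inequality on the translates of a fixed relatively compact smooth domain containing $\widetilde D\cup\sigma\widetilde D$. This gives
\begin{equation}\label{eq:means}
\sum_g\int_{g\widetilde D}|H-t_g|^3\le c,\qquad\sum_g|t_{g\sigma}-t_g|^3\le c.
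\end{equation}
We also have $\sum_g\int_{g\widetilde D}H^3=\int\varphi^3\,d\mu\in[a,ca]$. Hence $\|t\|_3$ is comparable to $a^{1/3}$ for large $a$. Since $t$ has finite support and $\sigma$ has infinite order, telescoping and H\"older's inequality give
\[
\max_gt_g^3\le\sum_g|t_{g\sigma}^3-t_g^3|\le c\|t\|_3^2\le ca^{2/3}.
\]
Thus, for $a\ge a_q$, deleting $q$ entries from $t$ leaves a vector of norm at least $\|t\|_3/2$. By the first inequality in \eqref{eq:means}, the mean of $\Phi$ satisfies $\Phi_D\ge a^{1/3}/c$.

If $\Phi$ vanishes on $L$, then $\eta(1-\Phi/\Phi_D)$ is $0$ on $C$ and $1$ on $L$. In that case \eqref{eq:poincare} gives $\capa L\le c_1/a$ for a constant $c_1$ independent of $q$. Under our hypothesis, therefore, $\Phi(y)>0$ for some $y\in L$. Then $H$ is positive at more than $q$ points over $y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ends}(c)}

We use the Loewner estimate (see \cite{Hei}): if a continuous $W^{1,3}$-function on a Euclidean ball of radius $2r$ takes the values $0$ and $1$ on two continua of diameter at least $r/2$, then its energy on the ball is at least an absolute positive constant.

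For each $a\ge1$, fix a smooth cutoff $\varphi'_a$ with values in $[0,1]$, equal to $1$ on $8B_a$, supported in $16B_a$, and with $\int|\nabla\varphi'_a|^3\le c$. Put
\[
n_a=\big(f_*(\varphi'_a)^3\big)^{1/3},\qquad w_a=\eta\big(n_a-(n_a)_D\big).
\]
By \eqref{eq:push}, \eqref{eq:poincare}, and \eqref{eq:hunt}, the test function $w_a$ vanishes on $C$ and satisfies
\begin{equation}\label{eq:wa}
\cE(w_a)\le c,\qquad n_a^3\le c(a+|w_a|^3)\ \text{ off }C'.
\end{equation}

Suppose that (c) fails. Let $I$ be large, and let $Q_1,\dots,Q_I\in\mathcal Q$ be torus knot exteriors in $Y\setminus C''$ whose fundamental groups map trivially to $\Pi$. Choose $\chi$ as in Section \ref{sec:tree}. The loops in the compact set $\supp\chi$ which are not contractible in $Y$ have diameters bounded away from zero. By the Poincar\'e inequality and the Loewner estimate in charts, there is $\kappa_*>0$ such that every solid torus in $Y$ containing such a loop has capacity at least $\kappa_*$. Choose $\varepsilon\le\min\{1,\kappa_*\}$ so small that
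\begin{equation}\label{eq:eps}
\varepsilon\sup|w_a|^3\le1\quad\text{for all }a\in\{1,2,4,\dots\}\text{ with }a\le2c_1/\kappa_*.
\end{equation}
Let $p$ be given by Proposition \ref{prop:Hardy} for this $\varepsilon$, and let $R$, $L$, $\psi$ be given by Lemma \ref{lem:bump}. Then $\kappa=\capa L$ satisfies $\kappa_*\le\kappa\le\cE(\psi)\le c/I$. Let $a$ be the power of two with $c_1<a\kappa\le2c_1$. Note that $a\ge I/c$.

Put $\zeta=u_L\psi$. This function equals $1$ on $L$ and vanishes off $R$, and $R$ is disjoint from $C'$. By \eqref{eq:change} and \eqref{eq:wa}, followed by \eqref{eq:cacc}, \eqref{eq:Hardy}, and \eqref{eq:eps},
\begin{equation}\label{eq:upper}
\begin{aligned}
\int_{8B_a}|\nabla(\zeta\circ f)|^3
&\le c\int_R(a+|w_a|^3)\big(|\nabla u_L|^3+u_L^3\rho^3\big)\\
&\le c\big(a\kappa+a\varepsilon+\cE(w_a)+\varepsilon\sup|w_a|^3\big)\le c.
\end{aligned}
\end{equation}
The constant does not depend on $I$.

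By Lemma \ref{lem:bump}(i), $\pi_1(R)\to\Pi$ is trivial. Hence the preimage of $R$ in $\widetilde M$ is a disjoint union of copies $R_g$ of $R$, where $g\in\Pi$. Let $L_g\subset R_g$ be the copy of $L$, and let $\zeta_g$ be the lift of $\zeta$ to $R_g$, extended by zero. We claim that
\begin{equation}\label{eq:lower}
\int_{8B_a}|\nabla(\zeta_g\circ\tilde f)|^3\ge1/c\quad\text{whenever }\tilde f(2B_a)\cap L_g\ne\emptyset.
\end{equation}

Let $x\in2B_a$ with $\tilde f(x)\in L_g$, and put $r=d(x)$. Since $B_a$ meets $S$, we have $B(x,2r)\subset8B_a$. Consider a path in $L$ which goes from $f(x)$ to the core and then runs around the core forever. Its maximal $f$-lift from $x$ leaves $B(x,r/2)$. Indeed, $f|B(x,r)$ lifts to $X$, where the path leaves every compact set by Lemma \ref{lem:bump}(ii). Along this lift, $\tilde f$ stays in $L_g$. Thus $\zeta_g\circ\tilde f=1$ on a continuum of diameter at least $r/2$ in $B(x,2r)$.

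Similarly, take a point of $S$ at distance $r$ from $x$. From this point, lift a path in $C$ which eventually runs around $\sigma$ forever. The maximal lift is unbounded, since the path leaves every compact set when lifted to $\widetilde M$. Thus $S\cap B(x,2r)$ contains a continuum of diameter at least $r/2$, and $\zeta_g\circ\tilde f=0$ on it. The Loewner estimate gives \eqref{eq:lower}.

The sets $R_g$ are disjoint. By \eqref{eq:upper} and \eqref{eq:lower}, there is an integer $q$, independent of $I$, such that $\tilde f(2B_a)$ meets at most $q$ of the sets $L_g$. For large $I$ we have $a\ge a_q$. Then Lemma \ref{lem:sheets} gives more than $q$ points of $\tilde f(2B_a)$ over one point of $L$, and these lie in different sets $L_g$. This contradiction proves (c), and with it Theorem \ref{thm:ends}.\qed

\begin{remark}\label{rmk:cable}
The argument does not apply to the cable spaces in a cabled union. Their fibers have infinite order in $\pi_1(M)$, so the corresponding domain $R$ need not lift to disjoint copies in $\widetilde M$. By Theorems \ref{thm:main} and \ref{thm:infinite}, cabled unions are the only orientable $3$-manifolds whose quasiregular ellipticity remains undecided.
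\end{remark}

\end{document}
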